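# Global solvability of pseudodifferential tube systems on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferra characterized the global solvability of a single operator $D_t+c(t,D_x)$ on $S^1\times\mathbb T^N$. We replace $S^1$ by an arbitrary closed $n$-manifold and the operator by an involutive system. We characterize global solvability in the first and top degrees of the associated complex, and global hypoellipticity. The criterion is invariant under homeomorphisms of the base. We then show that for $n\ge4$ no criterion with this invariance exists in any intermediate degree. The same example shows that Treves' homological condition is not sufficient for local solvability of smooth structures of corank one.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge1$. Put $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\langle\xi\rangle=2+|\xi|$. A function of $\xi\in\mathbb Z^N$ is *temperate* if it is bounded by $\langle\xi\rangle^D$ for some $D$.

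A *symbol* is a family $c_\xi=a_\xi+ib_\xi$ of smooth closed complex 1-forms on $M$ such that $\|c_\xi\|_{C^k}$ is temperate for every $k$. On $q$-forms in $t\in M$ with coefficients in $C^\infty(M\times\mathbb T^N)$, define
$$
\mathbb L^qu=\sum_{\xi\in\mathbb Z^N}e^{ix\cdot\xi}\,d_\xi\hat u(\cdot,\xi),\qquad d_\xi=d+ic_\xi\wedge .
$$
These operators form a complex. We call $\mathbb L^q$ *globally solvable* if its range is closed in $C^\infty$. We call $\mathbb L^0$ *globally hypoelliptic* if every distribution $u$ with $\mathbb L^0u$ smooth is smooth.

For $M=S^1$ and $c_\xi=c(t,\xi)\,dt$ we have $\mathbb L^0u=i(D_t+c(t,D_x))u\,dt$. If $c_\xi$ is linear in $\xi$, we obtain the complex of a tube structure of corank $N$.

### Previous results

Ferra [F] characterized global solvability for $M=S^1$. His conditions are a Diophantine bound on the mean of $c_\xi$ and logarithmic bounds $(\alpha)^\pm$, $(\beta)$ on the oscillation of a primitive of $b_\xi$.

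For $n\ge2$, the characterizations I know of concern special symbols:

- Exact forms of corank one were treated by Cardoso and Hounie [CaH].
- Real linear symbols were treated by Bergamasco and Petronilho [BP] on tori, and by Araújo, Ferra, Jahnke and Ragognette [AFJR] on closed manifolds in any corank.
- For complex forms of corank one, Hounie and Zugliani, extending [BCM, BCP], settled the first and top degrees and hypoellipticity in the real-analytic case [HZ1]. They also treated smooth forms when $M$ is an orientable surface or the imaginary part is exact [HZ2].

For certain pseudodifferential systems on tori, [AM] gives necessary conditions and sufficient conditions for global hypoellipticity.

### The criterion

Let $\mathcal Z$ be the set of $\xi$ for which all periods of $c_\xi$ lie in $2\pi\mathbb Z$. For $\xi\in\mathcal Z$ we have $b_\xi=dB_\xi$, and we fix any maximum point $t_\xi$ of $B_\xi$.

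For a real 1-form $b$ and a piecewise smooth path $\gamma:[0,1]\to M$, put
$$
\operatorname{drop}_b(\gamma)=\max_{0\le s\le1}\Big(-\int_{\gamma|[0,s]}b\Big).
$$

A *hill* of a closed real form $b$ is a nonempty connected open set $U\subset M$ with a function $B\in C(M)$ such that $B>0$ and $dB=b$ on $U$, and $B=0$ outside $U$. We allow $U=M$. The *height* of the hill is $\max B$. A *resonant hill* of a closed complex form $c$ is a hill $U$ of $\operatorname{Im}c$ such that $\int_\gamma c\in2\pi\mathbb Z$ for every loop $\gamma$ in $U$.

**Theorem 1.** *For every $M$ and every symbol, the following are equivalent.*

**(a)** *$\mathbb L^0$ is globally solvable.*

**(b)** *There is $D>0$ such that, for all $\xi\in\mathbb Z^N$ and $p\in M$, some path $\gamma$ starting at $p$ satisfies*
$$
\operatorname{length}(\gamma)\le\langle\xi\rangle^D,\qquad \operatorname{drop}_{b_\xi}(\gamma)\le D\log\langle\xi\rangle,
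$$
*and in addition:*

- *if $\xi\notin\mathcal Z$, then $\gamma$ is a loop and $\operatorname{dist}\big(\int_\gamma c_\xi,2\pi\mathbb Z\big)\ge\langle\xi\rangle^{-D}$;*
- *if $\xi\in\mathcal Z$, then $\gamma$ ends at $t_\xi$.*

**(c)** *There is $D>0$ such that:*

- *if $\xi\notin\mathcal Z$, no smooth closed form $c'$ with $\|c'-c_\xi\|_\infty\le\langle\xi\rangle^{-D}$ has a resonant hill of height at least $D\log\langle\xi\rangle$;*
- *if $\xi\in\mathcal Z$, every hill of $b_\xi$ of height at least $D\log\langle\xi\rangle$ contains $t_\xi$.*

*Moreover, $\mathbb L^0$ is globally hypoelliptic if and only if these conditions hold and $\mathcal Z$ is finite. If $M$ is orientable, $\mathbb L^{n-1}$ is globally solvable if and only if the symbol $-c$ satisfies them.*

No analyticity, homogeneity, exactness or restriction on the corank is assumed. On orientable surfaces the theorem covers the whole complex. For $M=S^1$ it reduces to Ferra's theorem (see the end of §4).

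Call two symbols $c,\tilde c$ *topologically conjugate* if there is a homeomorphism $h$ of $M$ such that, for all $\xi$, the function $C\circ h$ is a local primitive of $\tilde c_\xi$ whenever $C$ is a local primitive of $c_\xi$.

**Corollary 2.** *Global solvability of $\mathbb L^0$ is invariant under topological conjugacy. The same holds for $\mathbb L^{n-1}$ if $M$ is orientable.*

For a large class of systems of vector fields, all the inequalities disappear.

**Corollary 3.** *Let $\mathbb L=d_t+i\sum_{j=1}^Nb^j\wedge\partial_{x_j}$, where the $b^j$ are smooth closed real forms whose periods are algebraic numbers. Then $\mathbb L^0$ is globally solvable if and only if, for each $\xi\in\mathbb Z^N$, the form $b_\xi=\sum\xi_jb^j$ either has no hill, or has a primitive $B_\xi$ on $M$ with all sets $\{B_\xi>r\}$ connected or empty.*

### Intermediate degrees

**Theorem 4.** *Let $n\ge4$. There are a real function $B\in C^\infty(\mathbb R^n)$, with $B-t_n$ periodic under $2\pi\mathbb Z^n$, and a homeomorphism $h$ of $\mathbb R^n$, fixing $0$ and commuting with translations by $2\pi\mathbb Z^n$, such that*
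$$
B\circ h=t_n
$$
*and the complex $\mathbb L=d_t+i\,dB\wedge\partial_x$ on $\mathbb T^n\times\mathbb T$ has the following property. For each $1\le q\le n-2$ there is a smooth $f\in\overline{\operatorname{ran}\mathbb L^q}$ such that $\mathbb L^qu=f$ has no distribution solution in any neighbourhood of the origin.*

This symbol is topologically conjugate to that of $d_t+i\,dt_n\wedge\partial_x$. The latter complex is globally solvable in every degree by Lemma 5 below: on the mode $e^{i(\tau\cdot t+\xi x)}$ it acts as exterior multiplication by $i\tau-\xi e_n$, which is zero or has length at least 1. So for $n\ge4$, Corollary 2 holds in exactly the degrees $0$ and $n-1$.

Theorem 4 conflicts with a published statement. Consider a smooth structure of corank one with first integral $Z$. Treves conjectured that $\mathbb L^qu=f$ is locally solvable for all closed $f$ exactly when the reduced $q$-th homology of the fibres of $Z$ vanishes locally. A proof is presented in [CoH]. In our example $Z=x-iB$, and in the neighbourhoods $h((-\varepsilon,\varepsilon)^n)\times(-\varepsilon,\varepsilon)$ every nonempty fibre is homeomorphic to a cube. Also $\mathbb L^{q+1}f=0$. Hence the sufficiency assertion fails for $n\ge4$ and $1\le q\le n-2$.

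I have not located the step of [CoH] that fails. A likely source is a lemma of Treves [T, Lemma A.5], which underlies the Chanillo–Treves estimate for forms [ChT] and which Mantuano [M] showed to be false. The proof in §5 is independent of these papers. It does not concern real-analytic structures or the necessity of Treves' condition.

I do not give a criterion in the intermediate degrees, and I leave open whether Corollary 2 holds for $(n,q)=(3,1)$.

**Credit for ideas.** Solving along paths on which the primitive does not fall much goes back to [T, CaH]. The logarithmic threshold is the one in [F]. The reduction in §2 is standard. Section 5 uses the Smale–Williams solenoid map and Hörmander's method of disproving solvability with concentrated test functions.

## 2. Reduction to one estimate

Write $\|\cdot\|_k$ for Sobolev norms on $M$. Each $d_\xi$ defines an elliptic complex, so it has closed range. For $0\le q\le n-1$, let $\sigma_q(\xi)>0$ be its least nonzero singular value on $q$-forms. On functions, $\ker d_\xi=0$ if $\xi\notin\mathcal Z$. If $\xi\in\mathcal Z$, the kernel is spanned by $\exp(-i\int c_\xi)$, whose modulus is a constant multiple of $e^{B_\xi}$.

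**Lemma 5.**

1. *$\mathbb L^q$ is globally solvable if and only if $1/\sigma_q$ is temperate.*
2. *$\mathbb L^0$ is globally hypoelliptic if and only if $1/\sigma_0$ is temperate and $\mathcal Z$ is finite.*
3. *If $M$ is orientable, then $\sigma_{n-1}$ for $c$ equals $\sigma_0$ for $-c$.*
4. *$1/\sigma_0$ is temperate if and only if there is a temperate $K$ such that*
$$
\inf_{v\in\ker d_\xi}\|u-v\|_\infty\le K(\xi)\,\|d_\xi u\|_\infty\qquad(u\in C^\infty(M)).\tag{1}
$$

*Proof.* The operator $d_\xi+d_\xi^*$ differs from $d+d^*$ by a term of order zero with temperate $C^k$ norms. The elliptic estimate for $d+d^*$ and induction on $k$ give
$$
\|u\|_{k+1}\le\langle\xi\rangle^{D_k}\big(\|(d_\xi+d_\xi^*)u\|_k+\|u\|_0\big).\tag{2}
$$
Choose a $q$-form $u_\xi\perp\ker d_\xi$ with $\|u_\xi\|_0=1$ and $d_\xi^*d_\xi u_\xi=\sigma_q^2u_\xi$. Put $w_\xi=d_\xi u_\xi/\sigma_q$. Then $u_\xi+w_\xi$ is an eigenvector of $d_\xi+d_\xi^*$ with eigenvalue $\sigma_q$. By (2), every $C^k$ norm of $w_\xi$ is temperate on the set $\{\sigma_q\le1\}$.

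*Part 1.* Suppose $1/\sigma_q$ is temperate and $f\in\overline{\operatorname{ran}\mathbb L^q}$. Each $\hat f(\cdot,\xi)$ lies in the range of $d_\xi$. Its preimage orthogonal to the kernel is annihilated by $d_\xi^*$ and has $L^2$ norm at most $\|\hat f(\cdot,\xi)\|_0/\sigma_q$. By (2), these preimages decay rapidly in every Sobolev norm, so they define a smooth solution.

If $1/\sigma_q$ is not temperate, there are distinct $\xi_j$ with $\sigma_q(\xi_j)\le\langle\xi_j\rangle^{-j}$. The series $f=\sum_je^{ix\cdot\xi_j}d_{\xi_j}u_{\xi_j}$ converges in $C^\infty$, so $f\in\overline{\operatorname{ran}\mathbb L^q}$. A smooth solution would satisfy $\|\hat u(\cdot,\xi_j)\|_0\ge1$ for all $j$, which is impossible.

*Part 2.* If $\mathbb L^0u$ is smooth, each $\hat u(\cdot,\xi)$ is smooth by ellipticity. For $\xi\notin\mathcal Z$ it is the preimage estimated above. This proves sufficiency.

If $1/\sigma_0$ is not temperate, then $\sum_je^{ix\cdot\xi_j}u_{\xi_j}$ is a nonsmooth distribution with smooth image. If $\mathcal Z$ is infinite, use unit vectors of $\ker d_\xi$, $\xi\in\mathcal Z$, in the same way.

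*Part 3.* For a function $u$ and an $(n-1)$-form $\omega$,
$$
d(u\omega)=(du-ic_\xi u)\wedge\omega+u\,d_\xi\omega .
$$
By Stokes' theorem, the two operators are transposes of each other up to sign and the Hodge star.

*Part 4.* If (1) holds and $\sigma_0\le1$, then $1\le\operatorname{vol}(M)^{1/2}K\sigma_0\|w_\xi\|_\infty$. So $1/\sigma_0$ is temperate.

Conversely, let $u\perp\ker d_\xi$, so that $\|u\|_0\le C\|d_\xi u\|_\infty/\sigma_0$. We may assume $\|u\|_\infty>\|d_\xi u\|_\infty$. Then $|du|\le\Lambda\|u\|_\infty$ with $\Lambda=1+\|c_\xi\|_\infty$. Hence $|u|\ge\|u\|_\infty/2$ on a ball of radius $1/(2\Lambda)$, and $\|u\|_\infty\le C\Lambda^{n/2}\|u\|_0$. This gives (1). ∎

The last two assertions of Theorem 1 thus follow from the equivalence of (a), (b) and (c).

## 3. A tree lemma and a lattice lemma

**Lemma 6.** *Let $b$ be a closed real 1-form, $p\in M$ and $r>2$. Put $L=C_M(1+\|b\|_\infty)^{n-1}$, where $C_M\ge1$ is a suitable constant depending only on $M$. There are a connected open set $V\ni p$ and finitely many loops $\gamma_e$ based at $p$ such that:*

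1. *Each $\gamma_e$ has length at most $L$ and drop at most $r+1$. Every loop in $V$ is homologous to an integer combination of the $\gamma_e$.*
2. *Each point of $V$ is reached from $p$ by a path in $V$ of length at most $L$ and drop at most $r+1$.*
3. *If a closed real form $b'$ is exact on $V$ and $\|b'-b\|_\infty\le1/L$, then $b'$ has a hill $U\subset V$ of height at least $r-2$.*

*Proof.* Fix $\varepsilon_0\le1/4$ smaller than the convexity radius of $M$, and let $\varepsilon=\varepsilon_0/(1+\|b\|_\infty)$. Take a maximal $\varepsilon$-separated set containing $p$, and call its points vertices. There are $O(\varepsilon^{-n})$ vertices, and the open balls $O_v$ of radius $\varepsilon$ about them cover $M$.

Whenever two balls $O_v,O_w$ meet, join $v$ to $w$ by an edge made of two radial segments through a common point. Each edge has length less than $2\varepsilon$, and the integral of $|b|$ along it is at most $1/2$.

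For a subtree $\mathcal T$ containing $p$, let $\gamma_v$ be the tree path from $p$ to $v$, and put $H(v)=\int_{\gamma_v}b$. Choose $\mathcal T$ maximal among the subtrees with $H\ge-r$ at all vertices. Set
$$
V=\bigcup_{v\in\mathcal T}O_v .
$$
Tree paths have length $O(\varepsilon^{1-n})$. Following $\gamma_v$ by a radial segment proves part 2.

For each edge $e$ with both ends $v,w$ in $\mathcal T$, let $\gamma_e=\gamma_v\,e\,\gamma_w^{-1}$. Orient $e$ so that $\int_{\gamma_e}b\ge0$. At a vertex $v'$ of the outgoing part, the running integral of $b$ is $H(v')\ge-r$. At a vertex $w'$ of the returning part it is $H(w')+\int_{\gamma_e}b\ge-r$. So the drop is at most $r+1$. The balls and their intersections are convex, so each loop in $V$ is homotopic to an edge loop with vertices in $\mathcal T$. This proves part 1.

For part 3, let $B'$ be the primitive of $b'$ on $V$ with $B'(p)=0$. Suppose $z\in O_v\cap O_w$ with $v\in\mathcal T$ and $w\notin\mathcal T$. Maximality gives $H(v)<-r+1/2$. The integral of $b$ along $\gamma_v$ and then radially to $z$ is less than $-r+1$. Hence $B'(z)<2-r$.

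It follows that $\{B'\ge2-r\}$ is a closed subset of the compact set $M\setminus\bigcup_{w\notin\mathcal T}O_w\subset V$. The component of $p$ in $\{B'>2-r\}$, with the function $B'+r-2$ extended by zero, is the required hill. ∎

**Lemma 7.** *For each $\ell$ there is a constant $C$ with the following property. Let $z_1,\dots,z_J\in\mathbb Z^\ell$ have norms at most $R$, where $R\ge1$. Let $\kappa\in\mathbb C^\ell$ satisfy $\operatorname{dist}(\kappa\cdot z_j,\mathbb Z)\le\mu$ for all $j$. If $CR^{2\ell}\mu<1$, there is $\eta\in\mathbb C^\ell$ with $|\eta|\le CR^\ell\mu$ and $(\kappa-\eta)\cdot z_j\in\mathbb Z$ for all $j$.*

*Proof.* Write $\kappa\cdot z_j=m_j+e_j$ with $m_j\in\mathbb Z$ and $|e_j|\le\mu$. Let $z_1,\dots,z_s$ be a maximal linearly independent subfamily. If $s=0$, take $\eta=0$.

Otherwise choose a nonzero $s\times s$ minor $\Delta$ of this subfamily, so that $1\le|\Delta|\le R^s$. Cramer's rule gives $\eta$ with $\eta\cdot z_j=e_j$ for $j\le s$ and $|\eta|\le C'R^{s-1}\mu$. It also shows that every $\Delta z_j$ is an integer combination of $z_1,\dots,z_s$. Hence $(\kappa-\eta)\cdot z_j\in\Delta^{-1}\mathbb Z$ for all $j$.

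With $C=1+C'$, this number is within $CR^s\mu<R^{-s}\le1/|\Delta|$ of $m_j$. So it equals $m_j$. ∎

## 4. Proofs of Theorem 1 and its corollaries

**(b) ⇒ (a).** Along a path $\gamma$, put $\chi(s)=\exp\big(i\int_{\gamma|[0,s]}c_\xi\big)$. The derivative of $\chi(s)u(\gamma(s))$ is $\chi(s)(d_\xi u)(\gamma'(s))$. For the path in (b) this gives
$$
\big|\chi(1)u(\gamma(1))-u(p)\big|\le\operatorname{length}(\gamma)\,e^{\operatorname{drop}(\gamma)}\|d_\xi u\|_\infty\le\langle\xi\rangle^{2D}\|d_\xi u\|_\infty .
$$
If $\xi\notin\mathcal Z$, the left side is $|\chi(1)-1|\,|u(p)|$. We then use the elementary bound
$$
|e^{iz}-1|\ge C^{-1}\min\big(1,\operatorname{dist}(z,2\pi\mathbb Z)\big),\qquad z\in\mathbb C .
$$
If $\xi\in\mathcal Z$, subtract an element of $\ker d_\xi$ to make $u(t_\xi)=0$. The left side is then $|u(p)|$. In both cases (1) holds with $K$ temperate, and Lemma 5 gives (a).

**(a) ⇒ (c).** By Lemma 5, (1) holds with $K$ temperate. Let $(U,B)$ be a resonant hill of a closed form $c'$, of height $r\ge1$. Then $F=\exp(-i\int c')$ is single-valued on $U$, and we normalize it so that $|F|=e^B$.

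Fix a smooth $\varphi:\mathbb R\to[0,1]$ with $\varphi=0$ on $(-\infty,1/2]$, $\varphi=1$ on $[1,\infty)$ and $|\varphi'|\le3$. The function $u=\varphi(B)F$, extended by zero, is smooth, and
$$
d_\xi u=\varphi'(B)F\operatorname{Im}c'+i(c_\xi-c')u .
$$
Therefore
$$
\|u\|_\infty=e^r,\qquad\|d_\xi u\|_\infty\le9\|c'\|_\infty+e^r\|c_\xi-c'\|_\infty .
$$

If $\xi\notin\mathcal Z$, (1) gives
$$
1\le K(\xi)\big(9\|c'\|_\infty e^{-r}+\|c_\xi-c'\|_\infty\big).
$$
For $D$ large, independent of $\xi$, this rules out having both $e^{-r}\le\langle\xi\rangle^{-D}$ and $\|c_\xi-c'\|_\infty\le\langle\xi\rangle^{-D}$.

If $\xi\in\mathcal Z$, every hill of $b_\xi$ is resonant for $c'=c_\xi$. Suppose $t_\xi\notin U$. For $v\in\ker d_\xi$ we have $\|v\|_\infty=|v(t_\xi)|\le\|u-v\|_\infty$, so $\|u\|_\infty\le2\|u-v\|_\infty$. Now (1) gives $e^r\le18K(\xi)\|c_\xi\|_\infty$. Hence $r<D\log\langle\xi\rangle$ for $D$ large.

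**(c) ⇒ (b).** Apply Lemma 6 to $b_\xi$, $p$ and $r=D\log\langle\xi\rangle+3$. The length bound $L$ is temperate.

If $\xi\in\mathcal Z$, part 3 with $b'=b_\xi$ gives a hill inside $V$. By (c) it contains $t_\xi$, and part 2 gives the required path.

Now let $\xi\notin\mathcal Z$. Fix closed real forms $\omega_1,\dots,\omega_\ell$ with integer periods whose classes form a basis of $H^1(M;\mathbb R)$. Let $E$ be their complex span. Write $[c_\xi]=2\pi\sum\kappa_j[\omega_j]$. The vectors $z_e=(\int_{\gamma_e}\omega_j)_j\in\mathbb Z^\ell$ have norm $O(L)$.

Suppose that
$$
\operatorname{dist}\Big(\int_{\gamma_e}c_\xi,2\pi\mathbb Z\Big)\le\langle\xi\rangle^{-D'}\quad\text{for all }e.\tag{3}
$$
If $D'$ is large enough, independently of $\xi$ and $p$, Lemma 7 gives a form $\eta\in E$ with
$$
\|\eta\|_\infty\le\min\big(1/L,\langle\xi\rangle^{-D}\big),\qquad\int_{\gamma_e}(c_\xi-\eta)\in2\pi\mathbb Z\quad\text{for all }e .
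$$
By part 1 of Lemma 6, all periods of $c'=c_\xi-\eta$ in $V$ lie in $2\pi\mathbb Z$. In particular $\operatorname{Im}c'$ is exact on $V$. By part 3, $c'$ has a resonant hill of height at least $r-2$, contradicting (c).

So some $\gamma_e$ violates (3). This loop satisfies (b) with a larger constant. Theorem 1 is proved. ∎

The last implication used (c) only for forms $c'\in c_\xi+E$. We use this next.

**Proof of Corollary 2.** Assume that $\tilde c$ satisfies (c). The two symbols have the same set $\mathcal Z$. The second clause of (c) transfers through $h$, on choosing corresponding maximum points.

For $\eta\in E$ there are a smooth closed form $\tilde\eta$ and $g\in C(M)$ such that $G\circ h-g$ is a local primitive of $\tilde\eta$ whenever $G$ is a local primitive of $\eta$. Indeed, on a finite cover the functions $G_j\circ h$ have locally constant differences. A smooth partition of unity gives smooth functions with the same differences. Choosing $\tilde\eta$ and $g$ linearly in $\eta$, we have
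$$
\|\tilde\eta\|_\infty+\|g\|_\infty\le C\|\eta\|_\infty .
$$

Let $(U,B)$ be a resonant hill of $c_\xi-\eta$ of height $r>2$, and suppose $\|g\|_\infty<1$. On $h^{-1}(U)$ the periods of $\tilde c_\xi-\tilde\eta$ lie in $2\pi\mathbb Z$, and its imaginary part has the primitive $B\circ h+\operatorname{Im}g$. A component of the set where this function exceeds 1 is a resonant hill of height at least $r-2$.

Thus $c$ satisfies (c), with a larger $D$, for all $c'\in c_\xi+E$. This implies (b) for $c$. Conjugacy is symmetric, and for the top degree we apply the same argument to $-c$ and $-\tilde c$. ∎

**Proof of Corollary 3.** Here $c_\xi=ib_\xi$. So $\xi\in\mathcal Z$ exactly when $b_\xi$ is exact, and every hill of $b_\xi$ is resonant. A hill of $b_\xi$ of height $r$ is a hill of $b_{j\xi}$ of height $jr$, for $j\in\mathbb N$.

Assume (c) and let $j\to\infty$. A nonexact $b_\xi$ can have no hill. If $b_\xi$ is exact, its hills are the components of the sets $\{B_\xi>r\}$. Choosing $t_{j\xi}=t_\xi$, we see that they all contain $t_\xi$, so these sets are connected.

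Conversely, assume the stated condition and apply Lemma 6 with $r=3$. If $b_\xi$ is exact, the hill from part 3 contains $t_\xi$, and part 2 gives the path in (b).

If $b_\xi$ is not exact, it has no hill, so parts 1 and 3 show that some $\int_{\gamma_e}b_\xi$ is nonzero. This number is an integer combination of finitely many fixed algebraic numbers, with temperate coefficients. By Liouville's inequality its modulus is at least $\langle\xi\rangle^{-D}$. Hence (b) holds. ∎

**The case $M=S^1$.** Let $c_0(\xi)$ be the mean of $c(t,\xi)$. A loop in (b) has a temperate winding number $j\ne0$. Since $\operatorname{dist}(jc_0,\mathbb Z)\le|j|\operatorname{dist}(c_0,\mathbb Z)$, Ferra's Diophantine condition follows. The loop can be replaced by a single turn in the same direction without increasing its drop.

For loops, $\operatorname{drop}(\gamma^{-1})=\operatorname{drop}(\gamma)+\int_\gamma b_\xi$. So the direction in which $\int b_\xi\ge0$ is best for every $p$. For a symbol of order $m$, a primitive of $b_\xi$ varies by $O(1)$ on intervals of length $|\xi|^{-m}$. The drop bounds are therefore equivalent to his conditions $(\alpha)^\pm$ and $(\beta)$, up to the value of $D$. Conversely, his conditions give (b) with single turns and arcs.

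## 5. Proof of Theorem 4

We chain together $k$ solid tori, each winding twice around the next, inside a superlevel set. The first core circle bounds in that set. Nevertheless, a 1-form with period 1 on this circle has differential of size only $2^{-k}$ there. The chain can be built into a smooth function, and detected, at frequency $e^{O(\sqrt k)}$.

Fix a smooth nondecreasing $\zeta:\mathbb R\to[0,1]$ with $\zeta=0$ on $(-\infty,1/4]$ and $\zeta=1$ on $[3/4,\infty)$.

### Step 1. One doubling block

In $\mathbb R^3=\mathbb C\times\mathbb R$, let $S$ be the circle $\theta\mapsto(2e^{i\theta},0)$, and let $T$ be its open 1-neighbourhood. The curve
$$
S':\ \theta\mapsto\big((2+\tfrac12\cos\theta)e^{2i\theta},\ \tfrac12\sin\theta\big)
$$
lies in $T$ and is homologous there to $2S$. It is the $(2,1)$ torus knot, which is unknotted. So a smooth compactly supported isotopy of $\mathbb R^3$ carries $S$ to $S'$, with their orientations.

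Precede this isotopy by one that fixes $S$ and shrinks $\overline T$ into a thin neighbourhood of $S$. We obtain a smooth compactly supported isotopy $(g_s)_{0\le s\le1}$ with $g_0=\mathrm{id}$, whose endpoint $g=g_1$ satisfies
$$
g(S)=S',\qquad g(\overline T)\subset T .
$$

Choose $\rho\in C_c^\infty(T)$ with $0\le\rho\le1$, equal to 1 on $g(\overline T)$ and near $S$. Choose a compactly supported 1-form $\vartheta$ on $\mathbb R^3$ that is closed on $T$ and has $\int_S\vartheta=1$. Put $\rho'=\rho\circ g^{-1}$ and $\vartheta'=(g^{-1})^*\vartheta$. Then $\rho'\le\rho$.

On the solid torus $g(T)$, the forms $\vartheta'$ and $\vartheta/2$ are closed and have period 1 on the core $S'$. Hence there is $\phi\in C_c^\infty(\mathbb R^3)$ with
$$
\vartheta/2-\vartheta'=d\phi\quad\text{near }\operatorname{supp}\rho'.
$$

Let $P(y,s)=g_{\zeta(s)}^{-1}(y)$ and $\zeta_j=\zeta(s-j)$. Define a function $\psi$ and a 1-form $\alpha$ on $\mathbb R^3_y\times[0,3]_s$ as follows.

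| Range | $\psi$ | $\alpha$ |
|---|---|---|
| $0\le s\le1$ | $P^*\rho$ | $P^*\vartheta$ |
| $1\le s\le2$ | $\rho'$ | $(1-\zeta_1)\vartheta'+\zeta_1\vartheta/2+\phi\,d\zeta_1$ |
| $2\le s\le3$ | $(1-\zeta_2)\rho'+\zeta_2\rho$ | $\vartheta/2$ |

The pair $(\psi,\alpha)$ is smooth. It equals $(\rho,\vartheta)$ near $s=0$ and $(\rho,\vartheta/2)$ near $s=3$.

We have $d\alpha=0$ on $\{\psi>0\}$. In the first and third rows this holds because $\vartheta$ is closed on $T$. In the second row, $\alpha=\vartheta'+d(\zeta_1\phi)$ on that set.

For every $y$, the function $s\mapsto\psi(g_{\zeta(s)}(y),s)$ is nondecreasing. It is constant on $[0,2]$, and on $[2,3]$ we use $\rho'\le\rho$.

### Step 2. A chain of $k$ blocks

Define $(\psi_k,\alpha_k)$ on $\mathbb R^3\times\mathbb R$ by
$$
(\psi_k,\alpha_k)=
\begin{cases}
\big(\zeta(s+2)\rho,\ \zeta(s+3)\vartheta\big),& s\le0,\\[2pt]
\big(\psi(y,s-3l),\ 2^{-l}\alpha(y,s-3l)\big),&3l\le s\le3l+3,\quad 0\le l<k,\\[2pt]
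\big(\rho+\zeta_{3k}(1-\rho),\ 2^{-k}(1-\zeta_{3k})\vartheta\big),& s\ge3k .
\end{cases}
$$

Take a closed 2-form $\mu$ on $\mathbb R^3$, supported in a thin tube about $S$ on which $\rho=1$, with $\int\vartheta\wedge\mu=1$. A Thom form of $S$ will do. Since $H^2_c(\mathbb R^3)=0$, we have $\mu=d\nu$ with $\nu$ compactly supported. Put
$$
\beta=\nu\wedge d\big(\zeta(s+1)\big).
$$
This form is supported in $-1<s<0$, where $(\psi_k,\alpha_k)=(\rho,\vartheta)$.

These objects have the following properties.

**(P1)** We have $0\le\psi_k\le1$, with $\psi_k=0$ for $s\le-2$ and $\psi_k=1$ for $s\ge3k+1$. The forms $\alpha_k,\beta$ are supported in $-3\le s\le3k+1$. For $y$ outside a fixed compact set, they vanish and $\psi_k=\zeta_{3k}$. Every $C^j$ norm of $\psi_k$ and $\alpha_k$ is bounded uniformly in $k$.

**(P2)** On $\{\psi_k>0\}$, the form $d\alpha_k$ and each of its derivatives is $O(2^{-k})$.

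**(P3)** We have $\psi_k=1$ on $\operatorname{supp}d\beta$. Near $\operatorname{supp}\beta$ the form $\alpha_k$ does not depend on $k$, and $\int\alpha_k\wedge d\beta\ne0$.

**(P4)** There is an isotopy $G_s^k$ of the $y$-space, supported in a fixed compact set and equal to the identity for $s\le0$ and $s\ge3k+2$, such that $s\mapsto\psi_k(G_s^k(y),s)$ is nondecreasing for every $y$.

Properties (P1) and (P3) follow from the formulas. For (P2), note that $d\alpha_k=0$ on $\{\psi_k>0,\ s\le3k\}$, while for $s\ge3k$ the form $\alpha_k$ carries the factor $2^{-k}$.

For (P4), take $G_s^k=g_{\zeta(s-3l)}\circ g^l$ on the $l$-th block and $G_s^k=g^k$ on $[3k,3k+1]$. For $s\ge3k+1$, where $\psi_k=1$, take $G_s^k=(g_{1-\zeta(s-3k-1)})^k$. No bound on the derivatives of $G_s^k$ will be needed.

### Step 3. Other dimensions and degrees

Let $O\subset\mathbb R^3$ be an open ball containing the compact sets above. The product $O\times\mathbb T^{n-4}$ embeds as an open subset of the unit ball of $\mathbb R^{n-1}$. For $n=4$ this is a dilation. For $n>4$, use an embedding of $\mathbb T^{n-4}$ as a two-sided hypersurface of $\mathbb R^{n-3}$.

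Regard $\psi_k$ and $G_s^k$ as independent of the torus variables $\theta_1,\dots,\theta_{n-4}$. Extend them to $\mathbb R^{n-1}$ by $\zeta_{3k}$ and by the identity, respectively. For a chosen $0\le m\le n-4$, replace $\alpha_k$ and $\beta$ by
$$
\alpha_k\wedge d\theta_1\wedge\dots\wedge d\theta_m,\qquad
\beta\wedge d\theta_{m+1}\wedge\dots\wedge d\theta_{n-4},
$$
extended by zero. Properties (P1)–(P4) persist on $\mathbb R^{n-1}\times\mathbb R$, and $\psi_k$ does not depend on $m$.

The degrees of $\alpha_k$ and $\beta$ add up to $n-1$. If $1\le q\le n-3$, take $m=q-1$, so that $\deg\alpha_k=q$. If $q=n-2$, take $m=0$, so that $\deg\beta=q$.

### Step 4. The function $B$ and the homeomorphism $h$

Write $t=(t',t_n)$ and set
$$
\delta_k=e^{-\sqrt k},\qquad\lambda_k=\lceil k/\delta_k\rceil,\qquad A_k(t)=k^4(t',\,t_n-1/k),\qquad I_k=\tfrac1k+k^{-4}[-3,3k+2].
$$
We use only $k\ge k_0$. Here $k_0$ is so large that the intervals $I_k$ are disjoint, $I_k\subset(0,2/k]\subset(0,1]$, $\lambda_ke^{-k/2}\le1$, and $\delta:=\sum_{k\ge k_0}\delta_k<1$.

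Choose a smooth strictly increasing function $B_0$ on $[-\pi,\pi]$ with $B_0(s)=e^{-1/s}$ on $(0,1]$, $B_0(s)=s$ near $-\pi$, and $B_0(s)=s-\delta$ near $\pi$. On $[-\pi,\pi]^n$ put
$$
B(t)=B_0(t_n)+\sum_{k\ge k_0}\delta_k\,\psi_k(A_kt).
$$
By (P1), the $C^j$ norm of the $k$-th term is $O(k^{4j}e^{-\sqrt k})$. So $B$ is smooth, and $B(0)=0$. The function $B-t_n$ vanishes near $t_n=\pm\pi$ and depends only on $t_n$ when $|t'|\ge1$. We extend it periodically.

Define
$$
\Phi(t)=\big(k^{-4}G^k_s(k^4t'),\,t_n\big),\qquad s=k^4(t_n-1/k),
$$
for $t_n\in I_k$, and $\Phi(t)=t$ elsewhere in the cube. This is a homeomorphism, because it is made of homeomorphisms supported in disjoint boxes that shrink to $0$. Extend it so that it commutes with the lattice translations.

By (P4), each $\psi_k(A_k\Phi(t))$ is nondecreasing in $t_n$ on the cube. Hence $B\circ\Phi$ is strictly increasing in $t_n$. The map $\Psi(t)=(t',B(\Phi(t)))$ is therefore a continuous bijection of $\mathbb R^n$, and so a homeomorphism. It fixes $0$ and commutes with the lattice translations. Then $h=\Phi\circ\Psi^{-1}$ satisfies $B\circ h=t_n$.

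### Step 5. The right-hand side

Put
$$
Y_k(t)=\sum_{l\ge k}\delta_l-B(t),\qquad W_k=x+iY_k(t).
$$
Then $\mathbb LW_k=0$. Consequently $\mathbb L(F(W_k)\omega)=F(W_k)\,d\omega$ for every entire function $F$ and every form $\omega$ depending only on $t$.

For $t_n\in I_k$ we have $Y_k=\delta_k(1-\psi_k\circ A_k)-B_0(t_n)$, with $0\le\lambda_kB_0\le1$ and $k\le\lambda_k\delta_k\le k+1$. On this slab, therefore,
$$
\begin{aligned}
-1\le\lambda_kY_k&\le k+1&&\text{everywhere},\\
\lambda_kY_k&\ge k-1&&\text{where }\psi_k\circ A_k=0,\\
\lambda_kY_k&\le0&&\text{where }\psi_k\circ A_k=1 .
\end{aligned}\tag{4}
$$

Consider the two forms
$$
2^ke^{i\lambda_kW_k}A_k^*\alpha_k,\qquad e^{-i\lambda_kW_k}A_k^*\beta .\tag{5}
$$
They are supported in the slab $t_n\in I_k$, and their $t$-supports shrink to $0$. They are defined on $\mathbb T^n\times\mathbb T$ because $\lambda_k$ is an integer.

Call a sequence of forms *moderate* if each of its $C^j$ norms is at most $e^{O(\sqrt k)}$. We claim that $\mathbb L$ maps both sequences in (5) to moderate sequences. The images are
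$$
2^ke^{i\lambda_kW_k}A_k^*d\alpha_k,\qquad e^{-i\lambda_kW_k}A_k^*d\beta .
$$
We have $|e^{\pm i\lambda_kW_k}|=e^{\mp\lambda_kY_k}$. Derivatives and the pullback $A_k^*$ cost only powers of $\lambda_k$ and $k$, which are $e^{O(\sqrt k)}$. There are three cases.

- For the first form, where $\psi_k\circ A_k>0$, property (P2) cancels the factor $2^k$, and $e^{-\lambda_kY_k}\le e$.
- For the first form, where $\psi_k\circ A_k=0$, we use (P1) and $2^ke^{-\lambda_kY_k}\le2^ke^{1-k}\le e$.
- For the second form, (P3) and (4) give $e^{\lambda_kY_k}\le1$ on the support of $A_k^*d\beta$.

This proves the claim.

By Step 3, one of the forms in (5) has degree $q$. Call it $u_k$, and call the other $v_k$. By the claim, the series
$$
f=\sum_{k\ge k_0}2^{-k/2}\,\mathbb Lu_k
$$
converges in $C^\infty$. Thus $f\in\overline{\operatorname{ran}\mathbb L^q}$.

### Step 6. There is no local solution

Suppose that $\mathbb Lu=f$ near the origin, where $u$ has distribution coefficients. Choose a cutoff $0\le\chi(x)\le1$ with sufficiently small support, equal to 1 for $|x|\le x_0$, where $x_0>0$. For large $k$, the test forms
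$$
w_k=\chi(x)\,e^{-k^2W_k^2}\,v_k
$$
are supported in a fixed compact subset of the domain of $u$. By (4), $k^2Y_k\to0$ uniformly on their supports. Hence, uniformly there,
$$
e^{-k^2W_k^2}=e^{-k^2x^2}(1+o(1)).\tag{6}
$$

We have
$$
\mathbb Lw_k=\chi\,e^{-k^2W_k^2}\,\mathbb Lv_k+i\chi'(x)\,e^{-k^2W_k^2}\,dB\wedge v_k .
$$
The first term is moderate. By (4), each $C^j$ norm of $v_k$ is at most $e^{O(k)}$. So each $C^j$ norm of the second term is at most $e^{-k^2x_0^2+O(k)}$. Thus $\mathbb Lw_k$ is moderate.

Since $u$ has finite order on compact sets, integration by parts gives
$$
\Big|\iint f\wedge w_k\,dx\Big|=\big|\langle u,\mathbb Lw_k\rangle\big|\le e^{O(\sqrt k)}.\tag{7}
$$

On the other hand, only the $k$-th term of $f$ meets the support of $w_k$, and
$$
\mathbb Lu_k\wedge v_k=2^kA_k^*\Theta,\qquad\Theta=d\alpha_k\wedge\beta\ \text{ or }\ d\beta\wedge\alpha_k .
$$
By (P3) and Stokes' theorem, $\Theta$ is a compactly supported $n$-form, independent of $k$, with $\int\Theta\ne0$. The pullback $A_k^*$ preserves both $\int\Theta$ and $\int|\Theta|$. By (6),
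$$
\iint f\wedge w_k\,dx=2^{k/2}\,\frac{\sqrt\pi}{k}\Big(\int\Theta+o(1)\Big).
$$
This contradicts (7) as $k\to\infty$. Theorem 4 is proved. ∎

## References

[AFJR] G. Araújo, I. A. Ferra, M. R. Jahnke, L. F. Ragognette, *Global solvability and cohomology of tube structures on compact manifolds*, Math. Ann. 390 (2024).

[AM] F. de Ávila Silva, C. de Medeira, *Global hypoellipticity for a class of overdetermined systems of pseudo-differential operators on the torus*, arXiv:2007.07712.

[BCM] A. Bergamasco, P. Cordaro, P. Malagutti, *Globally hypoelliptic systems of vector fields*, J. Funct. Anal. 114 (1993).

[BCP] A. Bergamasco, P. Cordaro, G. Petronilho, *Global solvability for certain classes of underdetermined systems of vector fields*, Math. Z. 223 (1996).

[BP] A. Bergamasco, G. Petronilho, *Global solvability of a class of involutive systems*, J. Math. Anal. Appl. 233 (1999).

[CaH] F. Cardoso, J. Hounie, *Global solvability of an abstract complex*, Proc. Amer. Math. Soc. 65 (1977).

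[ChT] S. Chanillo, F. Treves, *On the lowest eigenvalue of the Hodge Laplacian*, J. Differential Geom. 45 (1997).

[CoH] P. Cordaro, J. Hounie, *Local solvability for a class of differential complexes*, Acta Math. 187 (2001), 191–212.

[F] I. A. Ferra, *Global solvability for a class of pseudodifferential operators on the torus*, arXiv preprint, August 2024.

[HZ1] J. Hounie, G. Zugliani, *Global solvability of real analytic involutive systems on compact manifolds*, Math. Ann. 369 (2017); *Part 2*, Trans. Amer. Math. Soc. 371 (2019), 5157–5178.

[HZ2] J. Hounie, G. Zugliani, *Tube structures of co-rank 1 with forms defined on compact surfaces*, J. Geom. Anal. 31 (2021).

[M] T. Mantuano, *Discretization of Riemannian manifolds applied to the Hodge Laplacian*, Amer. J. Math. 130 (2008); arXiv:math/0609599.

[T] F. Treves, *Study of a model in the theory of complexes of pseudodifferential operators*, Ann. of Math. 104 (1976).
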